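\documentclass[12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\allowdisplaybreaks[1]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Sph}{\mathbb S}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\ip}[2]{\langle#1,#2\rangle}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\T}{\mathcal T}
\newcommand{\Or}{\mathcal O}
\newcommand{\X}{\mathcal X}
\newcommand{\E}{\mathcal E}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\bn}{\mathbf n}

\title{The sharp Dirac--Sobolev inequality in every dimension}
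\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for every $d\ge2$ the best constant in
\[
 \norm{D_d\psi}_{2d/(d+1)}\ge S_d\norm{\psi}_{2d/(d-1)}
\]
on $\R^d$ is the Aubin--Talenti constant, and we determine all optimizers. The cases $d\le4$ are due to Seo. For $d\ge5$, a transport identity along the Dirac current replaces the dimension count for spinors used there. For $d\ge45$ we also correct the test function in the scalar Sobolev inequality by a first spherical harmonic. As a consequence we obtain a sharp div--curl inequality and a sharp gradient estimate for the Laplacian in all dimensions.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Problem and main result}
Let $d\ge2$ and $N_d=2^{\lfloor d/2\rfloor}$, and let $c_1,\dots,c_d$ be skew-Hermitian $N_d\times N_d$ matrices with $c_jc_k+c_kc_j=-2\delta_{jk}$. Write $c(x)=\sum x_jc_j$ and $D_d=\sum c_j\partial_j$, and let $\ip{\cdot}{\cdot}$ be the real part of the Hermitian product. Put
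\[
 p=\frac{2d}{d+1},\qquad q=\frac{2d}{d-1},\qquad
 \X_d=\{\psi\in L^q(\R^d;\C^{N_d}):D_d\psi\in L^p\}.
\]
We study the infimum of $Q_d(\psi)=\norm{D_d\psi}_p/\norm{\psi}_q$ on $\X_d\setminus\{0\}$. Spinors of constant direction show that it is at most the constant of Aubin and Talenti \cite{Aubin,Talenti},
\begin{equation}\label{eq:Sd}
 S_d=\inf_f\frac{\norm{\nabla f}_p}{\norm f_q}
 =\frac d2\Bigl(\frac\omega2\,|\Sph^d|\Bigr)^{1/d},\qquad
 \omega=\frac{4\,\Gamma(\frac{d+1}2)^2}{d\,\Gamma(\frac d2)^2}.
\end{equation}

Frank and Loss raised the problem in their work on magnetic zero modes \cite{FL22}. They conjectured \cite{FL-exist,FL} that Killing spinors, whose quotient is $\frac d2|\Sph^d|^{1/d}$, are optimal. Wang and Zhang \cite{WZ} showed that these critical points are unstable, and Bieganowski and Mederski \cite{BM} observed that $S_d$ is smaller. Seo \cite{Seo} then proved $\inf Q_d=S_d$ and classified the optimizers for $d=2,3,4$, leaving $d\ge5$ open. We settle all remaining dimensions.

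\begin{theorem}\label{thm}
Let $d\ge2$. Every $\psi\in\X_d$ satisfies
\begin{equation}\label{eq:sharp}
 \norm{D_d\psi}_p\ge S_d\norm\psi_q .
\end{equation}
A nonzero $\psi$ gives equality exactly when
\begin{equation}\label{eq:opt}
 \psi(x)=\frac{\eta}{(\varepsilon^q+|x-x_0|^q)^{(d-1)/2}}
 \quad\text{or}\quad
 \psi(x)=\frac{c(x-x_0)\eta}{(|x-x_0|^q+|\alpha x+\beta|^q)^{(d-1)/2}}
\end{equation}
with $\eta\in\C^{N_d}\setminus\{0\}$, $x_0,\beta\in\R^d$, $\varepsilon>0$, $\alpha\ge0$, and $\alpha x_0+\beta\ne0$.
\end{theorem}

The proof starts from the identities of \cite{Seo}, which hold for all $d\ge3$. For $d\ge45$ it also uses the sharp Aubin inequality of Wei, Yan, and Ye \cite{WYY}. Both inputs are stated in Section~\ref{sec:prelim}.

\subsection{Consequences}
The theorem passes to reducible Clifford modules, and hence to differential forms.

\begin{corollary}\label{cor}
Let $d\ge2$. Inequality \eqref{eq:sharp} holds for skew-Hermitian Clifford matrices of any size. In particular, for $F\in L^q(\R^d;\R^d)$ with divergence and curl in $L^p$,
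\begin{equation}\label{eq:divcurl}
 S_d\norm F_q\le\Bigl\lVert\Bigl((\Div F)^2+\sum_{j<k}(\partial_jF_k-\partial_kF_j)^2\Bigr)^{1/2}\Bigr\rVert_p ,
\end{equation}
and $S_d\norm{\nabla u}_q\le\norm{\Delta u}_p$ whenever $\nabla u\in L^q$ and $\Delta u\in L^p$. Both estimates are equalities for $F=\nabla u=x\,(1+|x|^q)^{-(d-1)/2}$.
\end{corollary}

The gradient estimate for $d\le4$ is \cite[Corollary~1.3]{Seo}.

\subsection{The coupled Euler--Lagrange system}
After normalization, critical points of $Q_d$ are the first components of solutions of
\begin{equation}\label{eq:coupled}
 D_dU=|V|^{q-2}V,\qquad D_dV=|U|^{q-2}U,\qquad U,V\in\X_d .
\end{equation}
The mass of a solution is $I=\int|U|^q\,dx=\int|V|^q\,dx$. Let $\Or_d$ be the orbit of the pairs
\[
 U=d^{(d-1)/2}(1+|x|^q)^{-(d-1)/2}\eta,\qquad V=-c(x)U\qquad(|\eta|=1)
\]
under translations, critical dilations, and $(U,V)\mapsto(U_{\mathcal K},-V_{\mathcal K})$, where $U_{\mathcal K}(x)=|x|^{-d}c(x)U(x/|x|^2)$. Theorem~\ref{thm} will follow from the next statement.

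\begin{theorem}\label{thm:pairs}
Let $d\ge5$. A nontrivial solution of \eqref{eq:coupled} with $I\le S_d^d$ belongs to $\Or_d$.
\end{theorem}

\subsection{Why two transport identities are needed}
Following Seo, and in the tradition of Hijazi \cite{Hijazi} and Frank and Loss \cite{FL}, we attach a conformal metric to a solution and compare its volume with the mass. Three defects enter: a twistor term $T$, a vector field $X$, and a scalar $\sigma$ measuring the failure of $V$ to be a Clifford multiple of $U$ by a vector. The last two have coefficients of the wrong sign where $|U|/|V|$ is far from one.

For $d=3,4$, the defect $\sigma$ is handled in \cite{Seo} by counting dimensions of spinors. We use instead that $\sigma^2$ satisfies a transport equation along the current of the pair, with a source controlled by $T$. This repairs the coefficient of $\sigma^2$ for all $d\ge5$ and completes the proof for $d\le44$.

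In higher dimensions our bound for the coefficient of $|X|^2$ is negative on part of the range. We then apply the Sobolev inequality to a nonconstant test function whose gradient is nearly a multiple of $X$. Such a function exists because the current is close to the gradient of a first spherical harmonic. A second transport identity shows that the resulting error is small in the region that matters. A barycenter improvement of the Sobolev inequality, needed here to fix the round metric, was applied to another Dirac problem in \cite{WZzero}.

\section{Preliminaries}\label{sec:prelim}

From now on $d\ge5$ and $\kappa=d/(d-1)$, unless stated otherwise.

\begin{proposition}[{\cite[Propositions~2.2, 6.1, Lemmas~2.3, 2.5, 2.6]{Seo}}]\label{prop:var}
The infimum of $Q_d$ is attained. Every minimizer $\psi$ has a positive multiple that is the first component of a solution of \eqref{eq:coupled} with $I=Q_d(\psi)^d$. Each pair in $\Or_d$ is a solution with $I=Q_d(U)^d=S_d^d$, and the positive multiples of these $U$ are exactly the spinors \eqref{eq:opt}.
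\end{proposition}

For $s=\tanh\tau\in(-1,1)$ we use the functions
\begin{gather*}
 r=\sqrt{1-s^2},\qquad t=\tanh\kappa\tau,\qquad
 w=\Bigl[\Bigl(\frac{1-s}2\Bigr)^\kappa+\Bigl(\frac{1+s}2\Bigr)^\kappa\Bigr]^{1-d},\\
 K=-\frac{w'}w=\frac{d(t-s)}{r^2}=\frac d{s+\coth(\tau/(d-1))},\qquad y=\frac Ks,
\end{gather*}
extended continuously to $[-1,1]$. Primes denote derivatives in $s$. The number $\omega$ is the mean of $w$ with respect to $r^{d-2}ds$ \cite[Lemma~4.7]{Seo}. We set
\begin{equation}\label{eq:h}
 h(s)=\frac d{r^d}\int_s^1r^{d-2}(\omega-w),\qquad G=h'+Kh,\qquad\text{so that}\quad r^2G=d(th+w-\omega).
\end{equation}
The functions $t,K,h$ are odd, and $w,y,G$ are even. The inequality $\Gamma(x+1)^2>(x+\frac14)\Gamma(x+\frac12)^2$ for $x>0$ \cite{Watson}, used at $x=\frac{d-1}2$ and $x=\frac d2$, gives
\begin{equation}\label{eq:omega}
 2-\frac1d<\omega<\frac{4d}{2d+1}.
\end{equation}

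Fix a nontrivial solution of \eqref{eq:coupled}. Put $\rho^2=|U|^2+|V|^2$ and, on $\Omega=\{\rho>0\}$,
\[
 \lambda=\frac{|U|^q+|V|^q}{\rho^2},\qquad g=\Bigl(\frac{2\lambda}d\Bigr)^2dx^2,\qquad \Psi=(\xi,\chi)=\frac{(U,V)}\rho .
\]
All differential operators on $\Omega$ refer to $g$. Vectors and spinors are written in the orthonormal frame $e_j=\frac d{2\lambda}\partial_j$. We write $D$ for the Dirac operator, $\T_j=\nabla_j+\frac1dc_jD$ for the twistor operator, and $R$ for the scalar curvature. The symbol $\fint$ is the average over $(\Omega,g)$, and $\norm\cdot$ is the corresponding $L^2$ norm. Define
\begin{gather*}
 s=|\chi|^2-|\xi|^2,\qquad b_j=2\ip{c_j\chi}\xi,\qquad X=\nabla s-b,\qquad \sigma^2=r^2-|b|^2\ge0,\\
 \Theta=|X|^2+\sigma^2,\qquad T_1=4|\T\xi|^2,\qquad T_2=4|\T\chi|^2,\qquad T=T_1+T_2 .
\end{gather*}
In the notation of \cite{Seo} we have $s=1-2a$, $b=2B$, and $K=d\gamma$, while our $X,T,\Theta$ are $-d,d^2,d^2$ times the quantities so named there.

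\begin{proposition}[{\cite[Lemmas~4.2--4.5, 5.2, proof of Proposition~4.6, Proposition~6.1]{Seo}}]\label{prop:seo}
\leavevmode
\begin{enumerate}
\item[\textup{(i)}] $\Psi$ and $\lambda$ are $C^2$ on $\Omega$, $\vol(g)<\infty$, and $T$ is integrable. Extended by zero, $\lambda^{(d-2)/2}$ is continuous, vanishes at infinity, and lies in $\dot H^1(\R^d)$.
\item[\textup{(ii)}] $\fint\Div Y=0$ for every locally Lipschitz $Y\in L^2$ with $\Div Y\in L^1$.
\item[\textup{(iii)}] On $\Omega$,
\begin{gather}
 D\xi=\tfrac d2\chi+\tfrac K2\bigl(c(\nabla s)\xi+(1-s)\chi\bigr),\quad
 D\chi=\tfrac d2\xi+\tfrac K2\bigl(c(\nabla s)\chi-(1+s)\xi\bigr),\label{eq:D}\\
 \Div(wb)=-d\,tw,\qquad \Div(wX)=-\tfrac w2\bigl((1+s)T_1-(1-s)T_2\bigr),\label{eq:flux}\\
 R=d(d-1)-T+\kappa^{-1}K^2\Theta-2\Div(KX).\label{eq:R}
\end{gather}
\item[\textup{(iv)}] Where $r>0$,
\begin{equation}\label{eq:kato}
 T_1\ge\frac{\kappa(1+t)^2}{2(1+s)r^2}|X|^2,\quad T_2\ge\frac{\kappa(1-t)^2}{2(1-s)r^2}|X|^2,\quad\text{hence}\quad T\ge\frac\kappa{r^2}|X|^2 .
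\end{equation}
\item[\textup{(v)}] If $T=\Theta=0$ on $\Omega$, then $(U,V)\in\Or_d$.
\end{enumerate}
\end{proposition}

Part (ii) is stated in \cite{Seo} for $C^1$ fields, and its cutoff proof applies unchanged to locally Lipschitz ones. The set $\{r=0\}$ is null, because $wb$ vanishes on it while $\Div(wb)$ does not. Elsewhere $|b|\le r$, $|X|\le r\sqrt T$, and $|\nabla s|\le r(1+\sqrt T)$. So if $\Phi(s)$ is continuous on $[-1,1]$ with $\Phi'=O(r^{-2})$, then $\Phi b$ and $\Phi X$ satisfy the hypotheses of (ii). This remains true after multiplication by a bounded locally Lipschitz function with gradient in $L^2$, and it covers all fields used below. In particular $R\in L^1$.

Put $\varrho_0=(|\Sph^d|/\vol(g))^{1/d}$. Since $|U|^q+|V|^q=w\lambda^d$, \eqref{eq:Sd} gives
\begin{equation}\label{eq:mass}
 \frac I{S_d^d}=\frac{\bar w}{\omega\varrho_0^d},\qquad \bar w=\fint w .
\end{equation}
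Let $v$ be bounded and locally Lipschitz with $\nabla v\in L^2$. Truncating $\lambda^{(d-2)/2}$ shows that $v\lambda^{(d-2)/2}\in\dot H^1(\R^d)$. The sharp Sobolev inequality, (ii), and H\"older's inequality then yield
\begin{equation}\label{eq:sob}
 \fint\Bigl(\frac{4(d-1)}{d-2}|\nabla v|^2+Rv^2\Bigr)\ge d(d-1)\varrho_0^2\fint v^2 .
\end{equation}

The last input is the sharp form of an inequality of Aubin \cite{Aubin79} and of Chang and Yang \cite{CY}. It is needed only for $d\ge45$.

\begin{theorem}[{\cite[Theorem~1.1]{WYY}}]\label{thm:wyy}
Give $\Sph^d$ its normalized measure. If $\varphi\in H^1(\Sph^d)$ and $\int z|\varphi|^{2d/(d-2)}=0$, where $z$ is the position vector, then
\[
 \norm\varphi_{2d/(d-2)}^2\le\norm\varphi_2^2+\frac{4\cdot2^{-2/d}}{d(d-2)}\norm{\nabla\varphi}_2^2 .
\]
\end{theorem}

\section{Pointwise identities}

\subsection{The profiles}

\begin{lemma}\label{lem:prof}
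For $0<s<1$ the following hold.
\begin{enumerate}
\item[\textup{(i)}] $(d-1)r^2K'=d-2sK-r^2K^2$, and $y$ is increasing with
\[
 \kappa\le y\le\frac d{2+(d-3)r}.
\]
Moreover $ry\le\kappa$, $K\le\kappa\tau$, and $rK\le\frac23\kappa$. If $K\ge\frac65$, then $\tau\ge K$.
\item[\textup{(ii)}] $w\ge2/(1+s^2)\ge2-s$, \ $2-w\le sK$, \ and \ $\kappa(w-1)\ge r^2(\frac K2+\frac\kappa4)$.
\item[\textup{(iii)}] $0\le h\le\omega-1$, \ $rG\le\frac{d^2\omega}{d^2-1}<2$, \ and \ $G\ge\frac{d-1}{d+2}y$.
\item[\textup{(iv)}] If $K\ge\frac65$, then $G\ge\frac d{d+2}(\omega K-t'h)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Differentiating $d\,t=d\,s+r^2K$ and using $r^2t'=\kappa(1-t^2)$ gives the equation for $K$, together with
\begin{equation}\label{eq:tprime}
 t'=\kappa\Bigl(1-\frac{2sK}d-\frac{r^2K^2}{d^2}\Bigr)=r^2K'+\frac{r^2K^2}d .
\end{equation}
With $\theta=\tau/(d-1)$ we have
\[
 \frac dy=s^2+s\coth\theta=s^2+1+r\,\frac{\sinh(d-2)\theta}{\sinh\theta}\ge2+(d-3)r,
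\]
which also gives $ry\le\kappa$. Near $0$, $y=\kappa+\frac{\kappa(d-3-\kappa)}{3(d-1)}s^2+O(s^4)$ is increasing. At a zero of $y'$ in $(0,1)$, the equation for $K$ gives
\[
 (d-1)r^2y''=2y\bigl(d-3-(1-2s^2)y\bigr)>0,
\]
so there is no first such zero. Finally, $\coth\theta\ge1/\theta$ gives $K\le d\tau/(d-1+s\tau)$. We have $\tau\sech\tau<\frac23$, and $s\tau\ge1$ holds from some $\tau_1<\frac65$ onward. As $K$ is increasing and $K(\tau_1)\le\tau_1$, the remaining claims follow.

(ii) The first bound is Jensen's inequality. Since $y$ increases, $2-w\le2\log(2/w)=2\int_0^sK\le sK$. The function $\kappa(w-1)-r^2(\frac K2+\frac\kappa4)$ vanishes at $s=1$, and the negative of its derivative is
\[
 \kappa K(w-s)+\frac\kappa2(1-s)-\frac{r^2K^2}{2(d-1)}.
\]
This is nonnegative because $w-s\ge r^2$ and $K\le d/2$.

(iii) On $[0,1]$ the function $\omega-w$ is increasing, has weighted mean zero, and is at most $(\omega-1)s$. This bounds $h$. Differentiating the last identity in \eqref{eq:h}, we get
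\begin{equation}\label{eq:G}
 (d+2)sG=r^2G'+d(\omega K-t'h),\qquad G(s)=\frac d{r^{d+2}}\int_s^1r^d(\omega K-t'h).
\end{equation}
The upper bound for $G$ follows from $K\le\kappa s/r$.

For the lower bound, $G(0)=d(2-\omega)$ and $G(1)=\frac d{d+2}\omega\,y(1)$, so it holds at both endpoints. Suppose $G-\frac{d-1}{d+2}y$ had a negative interior minimum. There $G'\ge0$ and $r^2G\le\frac d{d+2}\le d(2-\omega)$, so $th\le2-w\le sK$ by \eqref{eq:h}. Since $t'=\kappa\cosh^2\tau/\cosh^2\kappa\tau$ is decreasing, $t'\le t/s$, and thus $t'h\le K$. Now \eqref{eq:G} gives $G\ge\frac d{d+2}(\omega-1)y\ge\frac{d-1}{d+2}y$, a contradiction.

(iv) By (i), $(d-1)r^2K'\ge(d-3-\frac23\kappa)ry$ and $r^2K^2\le\frac23\kappa\,ry$. Hence $K^2\le\frac47dK'$, and $t'\le\frac{11}7r^2K'$ by \eqref{eq:tprime}. Since $t''\le0$ and $h'\le G\le2/r$,
\[
 (\omega K-t'h)'\ge K'\bigl(\omega-\tfrac{22}7r\bigr)>0\qquad\text{when }r\le\sech\tfrac65 .
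\]
So $\omega K-t'h$ is positive and increasing on $\{K\ge\frac65\}$. Insert this into the integral in \eqref{eq:G} and use $\int_s^1r^d\ge r^{d+2}/(d+2)$.
\end{proof}

\subsection{Transport along the current}

\begin{lemma}\label{lem:transport}
Almost everywhere on $\Omega$,
\begin{gather}
 \sum_i\bigl(X_i^2+|\nabla_ib+se_i|^2+(\nabla_i\sigma)^2\bigr)\le T+\frac{K^2\Theta}d,\label{eq:grad}\\
 \Bigl|b\cdot\nabla\sigma^2-\frac{2K}d\sigma^2\,b\cdot\nabla s\Bigr|\le2r\sigma\sqrt{T/\kappa}.\label{eq:transport}
\end{gather}
\end{lemma}

\begin{proof}
The maps $\gamma_0(\xi,\chi)=(-\xi,\chi)$ and $\gamma_j(\xi,\chi)=(c_j\chi,-c_j\xi)$ are anticommuting symmetric involutions. Hence $\gamma_0\Psi,\dots,\gamma_d\Psi$ are orthonormal, and the components of the unit vector $\Psi$ along them are $s,b_1,\dots,b_d$. What remains is
\[
 \Psi^\perp=(\xi^\perp,\chi^\perp)=\bigl((1+s)\xi-c(b)\chi,\ (1-s)\chi+c(b)\xi\bigr),\qquad|\Psi^\perp|=\sigma .
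\]
One checks that $\xi^\perp\perp c_j\chi$ and $\chi^\perp\perp c_j\xi$, that $\ip{\xi^\perp}\xi=\ip{\chi^\perp}\chi=\sigma^2/2$, and that $|\xi^\perp|^2=\frac{1+s}2\sigma^2$ and $|\chi^\perp|^2=\frac{1-s}2\sigma^2$.

Put $\Psi_i=\nabla_i\Psi+\frac12(c_i\chi,c_i\xi)$, so that $\ip\Psi{\Psi_i}=0$. Differentiating $s$, $b$, and $\sigma^2$ gives
\[
 X_i=2\ip{\gamma_0\Psi}{\Psi_i},\qquad \nabla_ib_j+s\delta_{ij}=2\ip{\gamma_j\Psi}{\Psi_i},\qquad \nabla_i\sigma^2=4\ip{\Psi^\perp}{\Psi_i}.
\]
By \eqref{eq:D},
\[
 \Psi_i=\T_i\Psi-\frac K{2d}c_i\Pi,\qquad \Pi=\bigl(\chi^\perp+c(X)\xi,\ -\xi^\perp+c(X)\chi\bigr),\qquad|\Pi|^2=\Theta .
\]
As $\sum c_i\T_i=0$, we have $4\sum|\Psi_i|^2=T+K^2\Theta/d$, and Bessel's inequality gives \eqref{eq:grad}.

Next, $c(b)\Psi^\perp=\bigl((1+s)\chi^\perp-\sigma^2\chi,\ \sigma^2\xi-(1-s)\xi^\perp\bigr)$. Therefore
\[
 \ip{c(b)\Psi^\perp}\Pi=\sigma^2(r^2-\sigma^2+b\cdot X)=\sigma^2\,b\cdot\nabla s,
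\]
and the left side of \eqref{eq:transport} equals $4|\ip{\Psi^\perp}{\sum b_i\T_i\Psi}|$. The relation $\sum c_i\T_i=0$ also implies $|\sum b_i\T_i\Psi|^2\le\kappa^{-1}|b|^2|\T\Psi|^2$, which finishes the proof.
\end{proof}

\subsection{The remainder}
Set
\[
 k=\frac{\kappa\omega}2,\qquad A=2kK-h,\qquad Y=AX+\frac\omega4K\sigma^2b,\qquad \M=G\,(b\cdot X-\sigma^2).
\]
By \eqref{eq:h} and \eqref{eq:flux},
\begin{equation}\label{eq:hdiv}
 \Div(hb)=d(w-\omega)+\M,\qquad \Div(hX)=\M+G\Theta-\frac h2\bigl((1+s)T_1-(1-s)T_2\bigr).
\end{equation}
The remainder in our estimate is
\[
 \E=\frac\nu{\kappa d}\,T+C|X|^2+a_d\,y\sigma^2,
\]
where
\begin{gather*}
 \nu=\kappa d\Bigl(k-\omega+1-\frac{\omega r}{4\kappa(d-3)}\Bigr),\qquad
 a_d=\Bigl(1-\frac3{5d}\Bigr)\frac{d-1}{d+2}-\frac12>0,\\
 C=0.069+\frac{|K|}2+\vartheta G-\frac\omega2K^2,\qquad \vartheta=1-\frac3{5d}-\frac1{d-1}.
\end{gather*}
The upper bound in \eqref{eq:omega} gives
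\[
 \nu\ge\frac{3-r}2+\frac1{2(2d+1)}\Bigl(\frac{7d^2-3}{(d-1)^2}-\frac{5d+3}{d-3}\,r\Bigr).
\]
Consequently
\begin{equation}\label{eq:nu}
 \nu\ge\tfrac45\ \text{ always},\qquad \nu\ge\tfrac12(3-r)\ \text{ if }d\ge8\text{ or }r\le\tfrac34 .
\end{equation}

\begin{proposition}\label{prop:point}
Almost everywhere on $\Omega$,
\[
 k\bigl(d(d-1)-R\bigr)-\M-\frac3{5d}G\Theta\ge\E+\Div Y .
\]
\end{proposition}

\begin{proof}
By \eqref{eq:R} and \eqref{eq:hdiv}, the left side equals
\[
 kT-\frac h2\bigl((1+s)T_1-(1-s)T_2\bigr)+\Bigl[\Bigl(1-\frac3{5d}\Bigr)G-\frac\omega2K^2\Bigr]\Theta+\Div(AX).
\]
Since $|h|\le\omega-1$, we may use \eqref{eq:kato}, and then \eqref{eq:h} and Lemma~\ref{lem:prof}(ii), to obtain
\begin{align*}
 (\omega-1)T-\frac h2\bigl((1+s)T_1-(1-s)T_2\bigr)&\ge\kappa\,\frac{\omega-1-th}{r^2}|X|^2\\
 &\ge\Bigl(\frac{|K|}2+\frac\kappa4-\frac G{d-1}\Bigr)|X|^2 .
\end{align*}

It remains to bound $\Div(K\sigma^2b)$ from above. From \eqref{eq:flux},
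\begin{equation}\label{eq:divb}
 \Div b=-d\,s-r^2K+K\,b\cdot\nabla s .
\end{equation}
Put $\Lambda=K'+(1+\frac2d)K^2\ge0$. Lemma~\ref{lem:prof}(i) gives $r^2\Lambda\le\kappa+r^2K^2\le\kappa(1+\frac49\kappa)$. Also
\[
 \sigma^2\,b\cdot\nabla s=r^2\sigma^2+\sigma^2(b\cdot X-\sigma^2)\le r^2\sigma^2+\tfrac14r^2|X|^2 .
\]
With \eqref{eq:transport} we conclude that
\begin{align*}
 \Div(K\sigma^2b)&\le\sigma^2\bigl(-d\,sK-r^2K^2+\Lambda\,b\cdot\nabla s\bigr)+2r|K|\sigma\sqrt{T/\kappa}\\
 &\le\bigl(\kappa-d\,sK+(d-3)rK^2\bigr)\sigma^2+\frac\kappa4\Bigl(1+\frac49\kappa\Bigr)|X|^2+\frac{rT}{\kappa(d-3)} .
\end{align*}
The upper bound for $y$ says that $d\,sK-(d-3)rK^2\ge2K^2$. After multiplication by $\omega/4$, this cancels the term $-\frac\omega2K^2\sigma^2$. The coefficient of $\sigma^2$ that is left is at least $(1-\frac3{5d})G-\frac\omega4\kappa\ge a_dy$. For the coefficient of $|X|^2$, note that $\frac\omega{16}(1+\frac49\kappa)\le\frac{13}{72}$ by \eqref{eq:omega}, and $\frac14-\frac{13}{72}>0.069$.
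\end{proof}

\section{Mass bounds}

Throughout this section we assume $I\le S_d^d$, and we put $k_1=k\frac{d-1}{d-2}$.

\begin{proposition}\label{prop:master}
Let $\phi$ be locally Lipschitz on $\Omega$ with $|\phi|\le0.03$ and $\nabla\phi\in L^2$. Then
\begin{equation}\label{eq:master}
 \fint e^\phi\E\le\fint e^\phi\bigl(Y\cdot\nabla\phi+k_1|\nabla\phi|^2\bigr)+2\norm{e^\phi-1}\,\norm{\sqrt\Theta}.
\end{equation}
Moreover,
\begin{equation}\label{eq:master0}
 \fint\E+k\Bigl(\fint R-d(d-1)\varrho_0^2\Bigr)\le0 .
\end{equation}
\end{proposition}

\begin{proof}
Let $x=\bar w/\omega$. By \eqref{eq:mass}, $\varrho_0^d\ge x$, and by \eqref{eq:hdiv}, $\fint\M=d\omega(1-x)$. Since $|b|^2+\sigma^2=r^2$, we have $|\M|\le rG\sqrt\Theta\le2\sqrt\Theta$, and hence $(\fint\M)^2\le\fint r^2G\,\fint G\Theta$.

Lemma~\ref{lem:prof} gives $r^2G\le1.09\,\omega$ and $r^2G\le2r\le r(2-r^2)w\le1.09\,w$. Using
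\[
 \log\frac1x\le1-x+\frac{(1-x)^2}{2\min\{x,1\}},
\]
we obtain
\begin{equation}\label{eq:log}
 k\,d(d-1)(1-\varrho_0^2)\le d\omega\log\frac1x\le\fint\M+\frac{0.55}d\fint G\Theta .
\end{equation}
Averaging Proposition~\ref{prop:point} now gives \eqref{eq:master0}.

For \eqref{eq:master}, apply \eqref{eq:sob} to $v=e^{\phi/2}$ and use \eqref{eq:log}. Since $0.55\,e^{0.06}<\frac35$, Proposition~\ref{prop:point} yields
\[
 \fint e^\phi(\E+\Div Y)\le k_1\fint e^\phi|\nabla\phi|^2+\fint\Bigl(\fint e^\phi-e^\phi\Bigr)\M .
\]
Integrate by parts on the left, and apply the Cauchy--Schwarz inequality to the last term.
\end{proof}

\subsection{Dimensions five to forty-four}

\begin{proposition}\label{prop:low}
If $5\le d\le44$, then $T=\Theta=0$ on $\Omega$.
\end{proposition}

\begin{proof}
Write
\[
 \E=\frac\nu{\kappa d}\Bigl(T-\frac\kappa{r^2}|X|^2\Bigr)+\Bigl(\frac\nu{dr^2}+C\Bigr)|X|^2+a_dy\sigma^2 .
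\]
All three coefficients are positive by \eqref{eq:nu} and Lemma~\ref{lem:low} below. Taking $\phi=0$ in \eqref{eq:master} shows that each term vanishes almost everywhere. Thus $T=\Theta=0$ by continuity.
\end{proof}

The required bound on $C$ is elementary. Put
\[
 q_0=K^2-2.5K+0.931,\qquad q_1=6.2K-3.08-0.45K^2 .
\]

\begin{lemma}\label{lem:low}
For $K\ge\frac65$ we have
\begin{equation}\label{eq:C}
 C\ge-q_0-\frac{q_1}d+\frac{\vartheta d}{d+2}\,t'\,(\omega-1-h).
\end{equation}
On $(-1,1)$, the function $\frac\nu{dr^2}+C$ is positive if $d\le44$, and it is at least $-0.027/r^2$ for every $d\ge5$.
\end{lemma}

\begin{proof}
By symmetry let $s\ge0$. First suppose $K\le\frac65$. We use $\nu\ge\frac45$, $rK\le\frac56$, $\frac\omega2\le1-\frac{0.45}d$, and
\begin{equation}\label{eq:thetaG}
 \vartheta G\ge\Bigl(1-\frac{4.6}{d+2}\Bigr)y .
\end{equation}
Since $y\ge K$, these give
\[
 \frac\nu{dr^2}+C\ge0.069+\Bigl(\frac32-\frac{4.6}{d+2}\Bigr)K-\Bigl(1-\frac{1.6}d\Bigr)K^2 .
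\]
The right side is concave in $K$ and positive at $K=0$. At $K=\frac65$ it equals $0.429+\frac{2.304}d-\frac{5.52}{d+2}>0$.

Now let $K\ge\frac65$, so that $r\le\sech K$ and $(1-s)K\le0.2$. By \eqref{eq:tprime} and \eqref{eq:omega}, $d\,t'(\omega-1)\le d-2K+0.52$. Lemma~\ref{lem:prof}(iv) gives
\[
 G\ge2K-1-\frac{3K-1.48}{d+2}+\frac d{d+2}\,t'(\omega-1-h).
\]
Multiply by $\vartheta$. Since $\vartheta\le2-\kappa$,
\[
 (0.6+\kappa)(2K-1)+\frac{\vartheta d}{d+2}(3K-1.48)\le6.2K-3.08,
\]
and \eqref{eq:C} follows.

We claim that
\begin{equation}\label{eq:j}
 r^2(jq_0+q_1)+\frac r2<\frac32\qquad(0\le j\le44).
\end{equation}
It is enough to treat the two extreme values of $j$. For $j=0$, the maximum of $q_1\sech^2K$ is attained at $K=\frac65$ and is below $1.14$, while $r/2<0.28$. For $j=44$, the function
\[
 4e^{-2K}(43.55K^2-103.8K+37.884)
\]
increases up to its maximum at $K=2.586\ldots$, which is below $1.38$. It is below $1$ for $K\le2.2$, and $r/2<0.11$ for $K\ge2.2$. This proves \eqref{eq:j}.

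Taking $j=d$ and using \eqref{eq:nu} gives positivity for $d\le44$. The general bound follows from the case $j=0$ and from $4e^{-2K}q_0<0.027$, where the maximum is at $K=2.688\ldots$.
\end{proof}

\subsection{Dimensions forty-five and higher}
In this subsection $d\ge45$. Then \eqref{eq:omega} gives
\begin{equation}\label{eq:consts}
 \kappa<1.023,\qquad 1\le k\le1+\frac{0.52}d,\qquad 1\le k_1\le1+\frac{1.6}d,\qquad a_d>0.42 .
\end{equation}
We measure the total defect by
\[
 \N^2=\fint(T+12y\sigma^2),\qquad\text{so that}\quad\norm{\sqrt\Theta}\le\N .
\]

By Hersch's normalization \cite{Hersch}, there is a conformal diffeomorphism $z$ from $\R^d\cup\{\infty\}$ to $\Sph^d\subset\R^{d+1}$ with $\fint z=0$. On $\Omega$ write
\[
 z^*g_{\Sph^d}=\varrho^2g,\qquad \Upsilon=\nabla\log\varrho,\qquad O=\varrho^{-1}dz .
\]
Thus $O$ is an isometry onto $z^\perp$. The function $\varphi=\varrho^{-(d-2)/2}$, extended by zero and transplanted to the sphere, satisfies the hypotheses of Theorem~\ref{thm:wyy}.

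\begin{lemma}\label{lem:round}
We have $\sqrt d\,\norm\Upsilon\le0.15\,\N$ and $\sqrt d\,\norm{\varrho-1}\le0.16\,\N$.
\end{lemma}

\begin{proof}
Theorem~\ref{thm:wyy} and the conformal invariance of the Yamabe energy read
\[
 \varrho_0^2\le\norm\varrho^2+2^{-2/d}\,\frac{d-2}d\norm\Upsilon^2,\qquad
 \fint R=d(d-1)\norm\varrho^2+(d-1)(d-2)\norm\Upsilon^2 .
\]
Lemma~\ref{lem:low} and \eqref{eq:kato} give $\E\ge-0.027\,T$. Hence, by \eqref{eq:master0},
\[
 1.27\,d\,\norm\Upsilon^2\le(1-2^{-2/d})(d-1)(d-2)\norm\Upsilon^2\le0.027\,\N^2 .
\]

For $v\ge0$, the inequality $v^{d-1}+d-2\ge(d-1)v$ gives
\[
 \frac{d-2}d(v-1)^2\le1-v^2+\frac2d(v^d-1).
\]
Taking $v=\varrho/\varrho_0$ and using $\fint\varrho^d\le\varrho_0^d$, we get $\norm{\varrho-\varrho_0}\le\norm\Upsilon$.

Finally, $|\varrho_0-1|\le2\N/d^2$. Indeed, if $\varrho_0<1$, then
\[
 1-\varrho_0\le\frac1d\log\frac\omega{\bar w}\le\frac{\omega-\bar w}d=\frac1{d^2}\fint\M\le\frac{2\N}{d^2}.
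\]
In the other direction, \eqref{eq:sob} and \eqref{eq:R} give $d(d-1)(\varrho_0^2-1)\le\fint K^2\sigma^2\le2\norm\sigma$, because $K^2|X|^2\le T$ and $rK^2\le2$.
\end{proof}

For a unit vector $e\in\R^{d+1}$ put $s_0=e\cdot z$ and $b_0=O^{*}e$, so that $\nabla s_0=\varrho b_0$. A subscript $0$ on a function of $s$ will mean evaluation at $s_0$. In particular $|b_0|=r_0$. Define
\[
 \delta^2=(s-s_0)^2+|b-b_0|^2+\sigma^2,\qquad \hat\delta=\min\{\delta,\tfrac13\},\qquad L=1+\bigl(|K|-\tfrac32\bigr)_+ .
\]

\begin{lemma}\label{lem:hardy}
There is a choice of $e$ for which $u=s^2L\hat\delta$ satisfies $d\,\norm u\le3.25\,\N$.
\end{lemma}

\begin{proof}
\emph{Step~1: A Poincar\'e inequality.} Put $\bn=sz+Ob\in\R^{d+1}$. Then $\tilde\bn=(\bn,\sigma)$ is a unit vector and $\delta=|\tilde\bn-(e,0)|$. The conformal change of the Levi-Civita connection gives
\[
 \nabla_i\bn=X_iz+O(\nabla_ib+se_i)+(\varrho-1)(sOe_i-b_iz)+O\bigl((\Upsilon\cdot b)e_i-b_i\Upsilon\bigr).
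\]
Summed over $i$, the squares of the last two terms are at most $(ds^2+r^2)(\varrho-1)^2$ and $(d-1)r^2|\Upsilon|^2$. By \eqref{eq:grad},
\[
 |\nabla\tilde\bn|\le\Bigl(T+\frac{K^2\Theta}d\Bigr)^{1/2}+\sqrt d\,\bigl((\varrho-1)^2+|\Upsilon|^2\bigr)^{1/2}.
\]
Here $K^2\Theta/d\le0.011\,T+\frac12y\sigma^2$. Lemma~\ref{lem:round} therefore gives
\[
 \norm{\nabla\delta}\le\norm{\nabla\tilde\bn}\le1.23\,\N .
\]

Choose $e$ so that the mean of $\varphi\bn$ over $\Sph^d$ is $me$ with $m\ge0$. The first eigenvalue of the sphere is $d$, and $|\nabla(\varphi\tilde\bn)|^2=\varphi^2|\nabla\tilde\bn|^2+|\nabla\varphi|^2$. Hence
\[
 \fint\varrho^2\Bigl|\bn-\frac m\varphi e\Bigr|^2\le\frac1d\norm{\nabla\tilde\bn}^2+\frac d4\norm\Upsilon^2\le0.0393\,\N^2 .
\]
Since $\bn\cdot e=1-\delta^2/2$, we have
\[
 \tfrac{35}{36}\hat\delta^2\le1-(\bn\cdot e)_+^2\le\min\Bigl\{1,\ \sigma^2+\Bigl|\bn-\frac m\varphi e\Bigr|^2\Bigr\}.
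\]
Using $1\le\min\{\varrho,1\}+|\varrho-1|$, we conclude that $\norm{\hat\delta}\le1.015\,(\norm\sigma+0.223\,\N)$.

\emph{Step~2: Transport of $\hat\delta^2$.} Let $\Phi=s^3L^2$. We claim that
\[
 r^2(\Phi'+K\Phi)\le3s^2L,\qquad 2r|\Phi|\le s^2L .
\]
For $|K|\le\frac32$ these say $(3+sK)r^2\le3$ and $2|s|r\le1$, and both hold. For $|K|\ge\frac32$ we have $rL\le0.447$, $(3+sK)r\le1.96$, and $r^2K'\le\kappa$, which again give both bounds.

Now average $\Div(\Phi\hat\delta^2b)$, using \eqref{eq:divb} and $b\cdot\nabla s\le r^2(1+\sqrt T)$. This gives
\begin{align*}
 d\norm u^2&\le\fint\Bigl(\hat\delta^2r^2\bigl[\Phi'+(\Phi'+K\Phi)\sqrt T\bigr]+2r|\Phi|\,\hat\delta\,|\nabla\delta|\Bigr)\\
 &\le\fint u\,\bigl(3\hat\delta+\sqrt T+|\nabla\delta|\bigr).
\end{align*}
Thus $d\norm u\le\norm{\sqrt T}+3.045\norm\sigma+1.91\,\N\le3.25\,\N$.
\end{proof}

We now choose the test function. Let $f$ be the odd function of $s$ given for $s\ge0$ by
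\[
 f=\tfrac12\bigl(K-\tfrac32\bigr)_++\bigl(\ell-\tfrac12\bigr)\bigl(K-\tfrac52\bigr)_+,\qquad
 \ell=\begin{cases}\frac12,&d\le200,\\ 1,&d>200,\end{cases}
\]
and put $F(s)=\int_0^sf$. Where $f>0$ we have $K\le\tau$ and $r\le2e^{-\tau}$. It follows that
\begin{equation}\label{eq:f}
 r|f|\le0.165\,\ell,\qquad 0\le F\le\tfrac12e^{-3}+\bigl(\ell-\tfrac12\bigr)e^{-5}\le\min\Bigl\{0.0283,\frac\ell{18}\Bigr\}.
\end{equation}
With $e$ as in Lemma~\ref{lem:hardy}, set $\phi=|s|^3(F_0-F)$. Then $|\phi|\le0.03$ and $\nabla\phi=-\tilde fX+E$, where
\[
 \tilde f=|s|^3f-3s|s|(F_0-F),\qquad E=|s|^3(\varrho f_0b_0-fb)+3s|s|(F_0-F)\,b .
\]

\begin{proposition}\label{prop:high}
If $d\ge45$, then $T=\Theta=0$ on $\Omega$.
\end{proposition}

\begin{proof}
We first estimate $E$. Since $r^2K'\le\kappa$, the function $f$ is $\ell\kappa$-Lipschitz in $\tau$. Also
\[
 \delta^2\ge2(1-ss_0-rr_0)\ge rr_0(\tau-\tau_0)^2 .
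\]
Hence $|f-f_0|\min\{r,r_0\}\le\ell\kappa\delta$. If $r_0\le r$, write $f_0b_0-fb=f(b_0-b)+(f_0-f)b_0$. Otherwise $|f_0|\le|f|$, and we write it as $f_0(b_0-b)+(f_0-f)b$. In both cases its length is at most $(|f|+\ell\kappa)\delta$. By \eqref{eq:f} it is also at most $\ell/3$. Therefore
\[
 |f_0b_0-fb|\le(|f|+\ell\kappa)\hat\delta .
\]
Similarly, $F$ is $0.165\,\ell$-Lipschitz in the angle $\arcsin s$, and the points $(s,r)$ and $(s_0,r_0)$ are at most $\delta$ apart. With \eqref{eq:f} this gives $|F_0-F|\le\ell\hat\delta/6$. As $\kappa|s|+r/2\le1.14$, we obtain
\[
 |\phi|\le\frac\ell6\,u,\qquad|E|\le1.14\,\ell u+\frac\ell6|\varrho-1| .
\]
Lemmas~\ref{lem:round} and~\ref{lem:hardy} and the choice of $\ell$ now give
\begin{equation}\label{eq:E}
 \norm E^2\le\frac{\ell^2}d\Bigl(\frac{3.705}{\sqrt d}+0.0267\Bigr)^2\N^2\le\frac{0.084}d\,\N^2 .
\end{equation}
Since $\ell^2\le d/180$, they also give
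\[
 2\norm{e^\phi-1}\norm{\sqrt\Theta}\le\frac{1.11\,\ell}d\,\N\norm{\sqrt\Theta}\le0.03\fint\Theta+\frac{0.06}d\,\N^2 .
\]

Next we complete the square in \eqref{eq:master}:
\[
 AX\cdot\nabla\phi+k_1|\nabla\phi|^2=k_1\Bigl|\Bigl(\frac A{2k_1}-\tilde f\Bigr)X+E\Bigr|^2-\frac{A^2}{4k_1}|X|^2\le J|X|^2+9k_1|E|^2,
\]
where
\begin{equation}\label{eq:J}
 J=\frac{A^2}{32k_1}-\frac98A\tilde f+\frac98k_1\tilde f^2 .
\end{equation}
For the other part of $Y$, we use $\sigma|b|\le r^2/2$, $r|K|\le0.682$, and $r|\tilde f|\le0.252$. They give
\[
 \frac\omega4|K|\sigma^2|b|\,|\nabla\phi|\le0.044\,\sigma|X|+0.171\,\sigma|E|\le0.025\,\Theta+0.04\,\sigma^2+0.2\,|E|^2 .
\]
Since $0.97\le e^\phi\le1.031$, the right side of \eqref{eq:master} is at most
\[
 \fint e^\phi\bigl((J+0.056)|X|^2+0.096\,\sigma^2\bigr)+\frac{0.89}d\,\N^2 .
\]

On the left side we use \eqref{eq:nu}, \eqref{eq:kato}, \eqref{eq:consts}, and Lemma~\ref{lem:high} below. They give
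\begin{align*}
 \E&\ge\frac{T+12y\sigma^2}{\kappa d}+\Bigl(\frac{1-r}{2dr^2}+C\Bigr)|X|^2+0.15\,\sigma^2\\
 &\ge\frac{T+12y\sigma^2}{\kappa d}+(J+0.06)|X|^2+0.15\,\sigma^2 .
\end{align*}
Thus \eqref{eq:master} implies $0.94\,\N^2\le0.89\,\N^2$. As $\N$ is finite, $\N=0$, and $T=\Theta=0$ by continuity.
\end{proof}

One inequality between functions of $s$ and $s_0$ remains to be checked.

\begin{lemma}\label{lem:high}
For $d\ge45$, we have $P:=\frac{1-r}{2dr^2}+C-J\ge0.06$.
\end{lemma}

\begin{proof}
By symmetry let $s\ge0$. Note that $3F\le0.085$.

\emph{Step~1: $K\le\frac65$.} Here $f=0$, $|\tilde f|\le0.085$, and $|A|\le2.43$, so $J\le0.43$. Also $s\le0.84$, because $\coth\theta\le\frac1\theta+\frac\theta3$ gives $K>1.21$ at $s=0.84$. By \eqref{eq:thetaG},
\[
 C\ge0.069+\frac K2-K^2+0.9\max\Bigl\{1,\frac K{0.84}\Bigr\}\ge0.51 .
\]

\emph{Step~2: Reduction to a function of $K$.} Let $K\ge\frac65$. We have $(1-s^3)f\le6e^{-2K}f\le0.028$. For $K\ge\frac52$ we have in addition $(1-s^3)f\le3e^{-5}$ and $3(F(1)-F)\le6e^{-5}$. Hence $\tilde f\ge f_*$, where
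\[
 f_*=\begin{cases}\max\{-0.085,\ f-0.115\},&K\le\frac52,\\ f-0.065,&K>\frac52 .\end{cases}
\]
Since $\tilde f\le f+0.085$ and $K\le d/2$, we have $2k_1\tilde f\le2K-1\le A$. So $J$ does not decrease when $\tilde f$ is replaced by $f_*$.

After this replacement, regard $h\in[0,\omega-1]$ as a free parameter in \eqref{eq:C} and \eqref{eq:J}. The derivative of $-J$ with respect to $h$ is $\frac A{16k_1}-\frac98f_*$. For $K>\frac52$ it is negative. For $K\le\frac52$ it is below $0.42$, whereas $\frac{\vartheta d}{d+2}t'>0.8$ by \eqref{eq:tprime}. The resulting lower bound for $C-J$ is therefore smallest at $h=\omega-1$.

For that value, $0\le A-(2K-1)\le(1.04K+1)/d$. Using $r\le\sech K$, we arrive at
\[
 P\ge P_0+\frac1d\Bigl(\frac{\cosh^2K-\cosh K}2-q_1-q_2\Bigr),
\]
where
\begin{gather*}
 P_0=-q_0-\frac{(2K-1)^2}{32}+\frac98f_*(2K-1-f_*),\\
 q_2=0.15K^2+1.8f_*^2+0.096\,(1.04K+1)\,\mathbf 1_{\{f_*<0\}} .
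\end{gather*}

\emph{Step~3: $\frac65\le K\le\frac52$.} Here $q_2\le K/2$, and convexity gives $\frac12(\cosh^2K-\cosh K)\ge6.8K-9$. Thus
\[
 P\ge P_0-\frac{5.92-0.1K-0.45K^2}{45}.
\]
The right side is a concave quadratic on each of $[1.2,1.56]$ and $[1.56,2.5]$. Its values at $1.2$, $1.56$, and $2.5$ exceed $0.3$, $0.079$, and $0.07$.

\emph{Step~4: $K>\frac52$.} Here $0\le f_*\le K-2$, so $q_1+q_2\le1.8K^2$. Also $\frac12(\cosh^2K-\cosh K)\ge0.1e^{2K}\ge1.8K^2$.

If $d>200$, then $P\ge P_0\ge1.5K-3.44>0.3$. If $d\le200$, then
\[
 P\ge-\frac9{32}K^2+1.145K-0.793+\frac{0.1e^{2K}-1.8K^2}{200}.
\]
For $K\le3$ the first three terms already sum to more than $0.11$. For $K=3+v$ with $v\ge0$, the bound $e^{2K}\ge403(1+2v+2v^2)$ gives $P\ge0.23-0.194v+0.112v^2>0.14$.
\end{proof}

\section{Cases of equality}

\begin{proof}[Proof of Theorem~\ref{thm:pairs}]
Propositions~\ref{prop:low} and~\ref{prop:high} give $T=\Theta=0$ on $\Omega$, and Proposition~\ref{prop:seo}(v) applies.
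\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm}]
For $d\le4$ this is \cite[Theorem~1.1]{Seo}. Let $d\ge5$. By Proposition~\ref{prop:var} a minimizer exists, and every minimizer $\psi$ gives a solution with $I=Q_d(\psi)^d\le S_d^d$. Theorem~\ref{thm:pairs} places this solution in $\Or_d$. Hence $Q_d(\psi)=S_d$ and $\psi$ has the form \eqref{eq:opt}. Conversely, every spinor \eqref{eq:opt} has quotient $S_d$ by the same proposition.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Decompose the module orthogonally into irreducible ones, and write $\psi=\sum\psi_\alpha$ accordingly. Since $p<2<q$, Minkowski's inequality and its reverse give
\[
 \norm{D_d\psi}_p^2\ge\sum_\alpha\norm{D_d\psi_\alpha}_p^2\ge S_d^2\sum_\alpha\norm{\psi_\alpha}_q^2\ge S_d^2\norm\psi_q^2 .
\]
On the exterior algebra the Dirac operator is $\mathrm d+\mathrm d^*$. Applying the inequality to a one-form gives \eqref{eq:divcurl}, and $F=\nabla u$ gives the gradient estimate.

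The field $F=x(1+|x|^q)^{-(d-1)/2}$ is a gradient, so $D_d(c(F)\eta)=-(\Div F)\eta$. The spinor $c(F)\eta$ belongs to the second family in \eqref{eq:opt}, and equality follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Aubin} T.~Aubin, \emph{Probl\`emes isop\'erim\'etriques et espaces de Sobolev}, J. Differential Geom. \textbf{11} (1976), 573--598.

\bibitem{Aubin79} T.~Aubin, \emph{Meilleures constantes dans le th\'eor\`eme d'inclusion de Sobolev et un th\'eor\`eme de Fredholm non lin\'eaire pour la transformation conforme de la courbure scalaire}, J. Funct. Anal. \textbf{32} (1979), 148--174.

\bibitem{BM} B.~Bieganowski and J.~Mederski, \emph{Explicit counterexamples to Frank--Loss optimizer conjectures for critical Dirac and vector Sobolev inequalities}, arXiv:2610.15787.

\bibitem{CY} S.-Y.~A. Chang and P.~C. Yang, \emph{A perturbation result in prescribing scalar curvature on $S^n$}, Duke Math. J. \textbf{64} (1991), 27--69.

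\bibitem{FL22} R.~L. Frank and M.~Loss, \emph{Which magnetic fields support a zero mode?}, J. Reine Angew. Math. \textbf{788} (2022), 1--36.

\bibitem{FL-exist} R.~L. Frank and M.~Loss, \emph{Existence of optimizers in a Sobolev inequality for vector fields}, Ars Inven. Anal. (2022), Paper No.~1.

\bibitem{FL} R.~L. Frank and M.~Loss, \emph{A sharp criterion for zero modes of the Dirac equation}, J. Eur. Math. Soc. \textbf{28} (2026), 305--331.

\bibitem{Hersch} J.~Hersch, \emph{Quatre propri\'et\'es isop\'erim\'etriques de membranes sph\'eriques homog\`enes}, C. R. Acad. Sci. Paris S\'er. A \textbf{270} (1970), 1645--1648.

\bibitem{Hijazi} O.~Hijazi, \emph{A conformal lower bound for the smallest eigenvalue of the Dirac operator and Killing spinors}, Comm. Math. Phys. \textbf{104} (1986), 151--162.

\bibitem{Seo} J.~Seo, \emph{Sharp Dirac--Sobolev inequalities in low dimensions}, arXiv:2611.37607.

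\bibitem{Talenti} G.~Talenti, \emph{Best constant in Sobolev inequality}, Ann. Mat. Pura Appl. \textbf{110} (1976), 353--372.

\bibitem{WZ} G.~Wang and M.~Zhang, \emph{Stability of spinorial Sobolev inequalities on $\mathbb S^n$}, arXiv:2508.09047.

\bibitem{WZzero} G.~Wang and M.~Zhang, \emph{Another sharp criterion for Dirac zero modes}, arXiv:2609.34958.

\bibitem{Watson} G.~N. Watson, \emph{A note on gamma functions}, Edinburgh Math. Notes \textbf{42} (1959), 7--9.

\bibitem{WYY} J.~Wei, Z.~Yan, and Z.~Ye, \emph{Sharp Aubin inequalities on $\mathbb S^n$}, arXiv:2610.23069 (version of 24 November 2026).

\end{thebibliography}

\end{document}
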